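\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\epsilon}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title[Pointwise bounds for the KSE in planar domains]{Global existence and pointwise bounds for the Kuramoto-Sivashinsky equation in planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the scalar Kuramoto-Sivashinsky equation, with or without a bounded drift, in two space dimensions. We prove that it is globally well posed for arbitrary Lipschitz data in every smooth bounded domain with Neumann conditions, convex or not, on every rectangular torus, and in unbounded domains such as the plane, a strip, or the exterior of an obstacle. The data need not decay. The maximal slope of a solution grows at most like a power of $\log t$. In a domain of diameter $L$, it is bounded for $t\ge L$ by a power of $\log L$, independently of the data. The proof combines a one-sided bound on the Laplacian, an approximate comparison principle, and a Liouville theorem for ancient solutions.
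\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the two-dimensional Kuramoto-Sivashinsky equation (KSE) in scalar form, with transport by a given field $\bv$, which may vanish:
\begin{equation}\label{e:kse}
\pa_t\phi+\bv\cdot\nabla\phi+\frac12|\nabla\phi|^2=-\Delta^2\phi-\Delta\phi\qquad\text{in }\Omega .
\end{equation}
The set $\Omega$ is a torus or a planar domain. In the second case we impose
\begin{equation}\label{e:bc}
\pa_n\phi=\pa_n\Delta\phi=0\qquad\text{on }\pa\Omega ,
\end{equation}
where $n$ is the outer normal. The equation goes back to \cite{KT76,Siv77}. In combustion, $\phi$ is the height of a flame front in a tube with cross-section $\Omega$.

We ask whether solutions exist for all time, and how steep they can become. The equation has no maximum principle, and its linearization has growing modes once $\Omega$ is large. In dimension one, the nonlinearity does not contribute to the balance of $\int|\nabla\phi|^2$, and global existence follows \cite{NST85,Tad86}. In dimension two it contributes $\int|\nabla\phi|^2\Delta\phi$, which has no sign.

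In dimension one, much work has gone into bounds in terms of the period $L$. The relation with entropy solutions of Burgers' equation was exploited in \cite{GO05}, and led to logarithmic bounds on certain space-time averages \cite{Otto09,GJO15}. At fixed large times, the bound $\|\phi_x\|_{L^2}\le CL^{5/6}$ was proved in \cite{IKX26}. On the line, Li, Ke, Qiu, and Zhang \cite{LKQZ26} showed that $\|\phi_x(t)\|_{L^\infty}\le C(1+\log t)^{13}$ if the initial slope is in $L^2$.

In dimension two, global existence for general data is listed as open in \cite{AMM26}. It has been established for thin or anisotropic domains under size restrictions \cite{ST92,BKRZ14,KM23}, for small data with at most one growing mode in each direction \cite{AM19,AM21}, and for radial solutions in an annulus \cite{BBT03}. Regularity criteria are given in \cite{LRY22}. Feng and Mazzucato \cite{FM22} obtained global solutions on any torus when $\bv$ has a dissipation time that is small in terms of the data; see \cite{CDFM21} for shear flows. The results of \cite{All26} concern a different multidimensional equation, with a scalar Burgers nonlinearity.

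We prove that solutions of \eqref{e:kse}--\eqref{e:bc} are global for all Lipschitz data and all bounded $\bv$, in smooth domains of any shape, and that
\begin{align*}
\|\nabla\phi(t)\|_{L^\infty}&\le C\big(\|\nabla\phi_0\|_{L^\infty}+\log^{p}(e+t)\big),\\
\|\nabla\phi(t)\|_{L^\infty}&\le C\big(L/t+\log^{p}(e+L)\big).
\end{align*}
Here $L$ is the diameter of $\Omega$ and $p$ is an absolute constant. The constant $C$ depends only on $\|\bv\|_{L^\infty}$ and on the local geometry of the boundary. The first bound therefore also holds in unbounded domains, including $\RR^2$. The precise statement is Theorem \ref{t:main}.

The proof has three parts. First, we write $\phi=\chi+4V$, where $\Delta\chi+2V^2$ is equal to a constant $\Lambda(t)$, chosen as small as possible. The operator $-\Delta+V$ then has a positive null function $\rho$. For the leading part of the equation, the derivative of $\Lambda$ is bounded by minus a sum of squares weighted by $\rho$, plus a boundary integral. The sign comes from the identity behind Miranda's maximum principle for planar biharmonic functions \cite{Mir48}. The resulting bound is an analog of Oleinik's one-sided inequality \cite{Ole57}, and the use of a ground state as a weight is modeled on Perelman's $\lambda$-functional \cite{Per02}. On concave parts of $\pa\Omega$ the boundary integral has the wrong sign, and we learn only that $\Lambda$ is much smaller than $\|\nabla\phi\|_{L^\infty}^{4/3}$.

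Second, we show that this suffices to compare $\phi$, up to small errors, with subsolutions of the Hamilton-Jacobi equation $\pa_t\psi+\frac12|\nabla\psi|^2=0$. Comparing $\phi$ with time-rescaled copies of itself, in the spirit of \cite{BC81}, we bound the speed at which $\phi$ decreases on shorter and shorter time scales. Third, a Liouville theorem turns this bound into a pointwise bound on the slope. The rescaling by the maximal slope and the loss of one error per scale also appear in the one-dimensional argument of \cite{LKQZ26}, which follows minimizing paths as in \cite{KKS05}.

Our argument is two-dimensional in an essential way, and we prove nothing in higher dimensions. We have not tried to optimize $p$.

We write $\|\cdot\|_q$ for the $L^q$ norm in space, $B_R$ for the disc of radius $R$ about the origin, and $\phi(t)$ for $\phi(\cdot,t)$. A function $g$ is called \emph{Neumann} if $\pa_ng=0$ on $\pa\Omega$. On the torus, all boundary conditions and boundary terms are to be ignored.

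The paper is organized as follows. In Section \ref{s:main}, we state the main theorem and reduce it to a statement about a rescaled equation. Section \ref{s:scaled} contains the one-sided bound and the comparison argument. In Section \ref{s:ancient}, we prove the Liouville theorem and complete the proof.

\section{The KSE in planar domains}\label{s:main}

Fix $r_0>0$ and constants $M_k$, $k\ge1$. We call a connected open set $\Omega\subset\RR^2$ \emph{uniformly smooth} if, within distance $r_0$ of each boundary point, $\Omega$ is the region above a graph whose $k$-th derivative is bounded by $M_k$. Every smooth bounded domain has this property for some $r_0$ and $M_k$, and dilation by a factor larger than one preserves it. We call $\Omega$ \emph{admissible} if it is one of the following:
\begin{itemize}
\item a bounded uniformly smooth domain;
\item a rectangular torus with periods at least $r_0$;
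\item an unbounded uniformly smooth domain that contains bounded uniformly smooth domains $\Omega_m$ with $\Omega_m\cap B_m=\Omega\cap B_m$ for all large $m$.
\end{itemize}
The plane, a half-plane, a strip, and the exterior of a smooth obstacle are of the third kind. Distances in $\Omega$ are measured along paths in $\Omega$ and denoted by $d(x,y)$. We fix $A\ge\|\bv\|_{L^\infty(\Omega\times(0,\infty))}$. In this section and the next, $C$ and $c$ are positive constants that depend only on $r_0$, $(M_k)$, and $A$.

Let $S(t)$ be the solution operator of $\pa_t+\Delta^2$ with the conditions \eqref{e:bc}. Its kernel $G$ satisfies the classical estimates
\[
|D_x^jG(t,x,y)|\le Ct^{-(2+j)/4}\exp\big(-c\,d(x,y)^{4/3}t^{-1/3}\big),\qquad 0<t\le1,\quad j\le3;
\]
see \cite{EI70,Sol65}. These estimates are obtained from local half-space parametrices, so that only the local geometry enters. Since $S(t)1=1$, they give for $0<t\le1$
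\begin{equation}\label{e:semigroup}
\begin{gathered}
\|D^jS(t)f\|_\infty\le Ct^{-j/4}\|f\|_\infty\qquad(0\le j\le3),\\
t^{-1/4}\|S(t)g-g\|_\infty+\sum_{j=1}^3t^{(j-1)/4}\|D^jS(t)g\|_\infty\le C\|\nabla g\|_\infty .
\end{gathered}
\end{equation}

\begin{definition}\label{d:mild}
Let $\nabla\phi_0\in L^\infty(\Omega)$. A function $\phi$ is a \emph{mild solution} of \eqref{e:kse}--\eqref{e:bc} on $[0,T]$ with data $\phi_0$ if $\phi-\phi_0$, $\nabla\phi$, and $t^{1/4}D^2\phi$ are bounded on $\Omega\times(0,T]$, and
\begin{equation}\label{e:mild}
\phi(t)=S(t)\phi_0-\int_0^tS(t-s)\Big(\Delta\phi+\bv\cdot\nabla\phi+\frac12|\nabla\phi|^2\Big)(s)\,ds .
\end{equation}
\end{definition}

Our main result is the following.

\begin{theorem}\label{t:main}
Let $\Omega$ be admissible, let $\bv$ be bounded and measurable, and let $\nabla\phi_0\in L^\infty(\Omega)$. Then \eqref{e:kse}--\eqref{e:bc} has a unique mild solution on $[0,T]$ for every $T>0$. With $p=252$,
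\begin{equation}\label{e:mainA}
\|\nabla\phi(t)\|_\infty\le C\big(\|\nabla\phi_0\|_\infty+\log^p(e+t)\big),\qquad t>0 .
\end{equation}
If $\Omega$ is a bounded domain or a torus, with diameter $L$, then also
\begin{equation}\label{e:mainB}
\|\nabla\phi(t)\|_\infty\le C\Big(\frac Lt+\log^p(e+L)\Big),\qquad t>0 .
\end{equation}
\end{theorem}

\begin{remark}
On the torus, and for bounded $\bv$, the local solutions with $L^2$ data constructed in \cite{FM22} are Lipschitz for $t>0$. Indeed, the gradient of the semigroup maps $L^1$ to $L^4$ and $L^2$ to $L^\infty$, with the integrable singularities $t^{-5/8}$ and $t^{-1/2}$. These solutions are therefore global and satisfy \eqref{e:mainB}, with no condition on the dissipation time. For $L$-periodic functions of one variable, \eqref{e:mainB} gives $\|\phi_x(t)\|_{L^2(0,L)}\le CL^{1/2}\log^p(e+L)$ when $t\ge L\ge1$.
\end{remark}

\subsection{Short-time existence with Lipschitz data}

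\begin{lemma}\label{l:local}
Let $U\ge\max(1,\|\nabla\phi_0\|_\infty)$. There is a mild solution on $[0,cU^{-4/3}]$, and on this interval
\[
t^{-1/4}\|\phi(t)-\phi_0\|_\infty+\sum_{j=1}^3t^{(j-1)/4}\|D^j\phi(t)\|_\infty\le CU .
\]
Mild solutions are unique. The same holds if the term $\Delta\phi$ in \eqref{e:kse} is multiplied by a constant in $[0,1]$.
\end{lemma}

\begin{proof}
Let $\|\phi\|_X$ be the supremum over $(0,T]$, $T\le1$, of $\|\nabla\phi\|_\infty+t^{1/4}\|D^2\phi\|_\infty$. By \eqref{e:semigroup}, $\|S(\cdot)\phi_0\|_X\le CU$. On the set $\|\phi\|_X\le2CU$, the integral in \eqref{e:mild} vanishes at $\phi=0$ and has Lipschitz constant at most $C'(T^{1/2}+T^{3/4}U)$. The contraction mapping theorem gives existence for $T=cU^{-4/3}$. The same estimate on successive short intervals gives uniqueness. The bounds on $\phi-\phi_0$ and $D^3\phi$ follow by inserting the bound on $\|\phi\|_X$ into \eqref{e:mild}.
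\end{proof}

In particular, a solution can be continued as long as its gradient stays bounded. If $\bv$ is smooth, Schauder estimates \cite{Sol65} show that $\phi$ is smooth up to the boundary for $t>0$.

\subsection{Global existence}

Suppose that $|\nabla\phi|\le U$ on some time interval, with $U\ge1$, and set $\ep=U^{-1/3}$. The function $\ep^2\phi(\ep x,t_1+\ep^4t)$, which we again call $\phi$, is defined on the dilated domain $\ep^{-1}\Omega$. It satisfies \eqref{e:bc} and
\begin{equation}\label{e:scaled}
\pa_t\phi+\Delta^2\phi+\frac12|\nabla\phi|^2=f:=-\ep^2\Delta\phi-\ep^3\bv\cdot\nabla\phi,\qquad|\nabla\phi|\le1,
\end{equation}
where still $|\bv|\le A$. The next proposition says that the bound on the gradient improves.

\begin{proposition}\label{p:key}
There is $\delta>0$, depending only on $r_0$, $(M_k)$, and $A$, with the following property. Let $\Omega$ be an admissible bounded domain or torus, and let $\bv$ be smooth. Let $\phi$ be a mild solution of \eqref{e:scaled}, \eqref{e:bc} in $\ep^{-1}\Omega$ on $[-1,T]$, where
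\[
\ep\le\delta,\qquad T\ge1/\delta,\qquad\ep^{1/84}\log T\le\delta .
\]
Assume that
\[
\text{\rm(i)}\quad\|\nabla\phi(0)\|_\infty\le\delta\qquad\text{or}\qquad\text{\rm(ii)}\quad\osc\phi(0)\le\delta T .
\]
Then $\|\nabla\phi(T)\|_\infty\le1/4$.
\end{proposition}

The proposition is proved at the end of Section \ref{s:ancient}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Assume first that $\Omega$ is a bounded domain or a torus and that $\bv$ is smooth. Let $K$ be a large constant.

Fix $t_*>0$, and set $U_0=\|\nabla\phi_0\|_\infty$ and $U=K(U_0+\log^p(e+t_*))$. Suppose that there is a first time $t_0\le t_*$ at which $\|\nabla\phi(t_0)\|_\infty=U$. By Lemma \ref{l:local}, $\|\nabla\phi\|_\infty\le CU/K$ up to time $cK^{4/3}U^{-4/3}$, so $t_0$ exceeds this time. Rescale $[0,t_0]$ to $[-1,T]$, with $\ep=U^{-1/3}$. Then $T\ge cK^{4/3}-1$, the rescaled gradient at time $0$ is at most $C/K$, and
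\[
\ep^{1/84}\log T\le U^{-1/252}\Big(\log(e+t_*)+\frac43\log U\Big).
\]
If $K$ is large, Proposition \ref{p:key} applies in case (i). It gives $\|\nabla\phi(t_0)\|_\infty\le U/4$, a contradiction. Hence the solution is global and satisfies \eqref{e:mainA}.

Next, let $B(t)=K(L/t+\log^p(e+L))$. We have $\|\nabla\phi(t)\|_\infty<B(t)$ for small $t$. Suppose that equality holds for the first time at $t_0$. Set $U=2B(t_0)$ and $\theta=\min(t_0/2,L)$. Then $|\nabla\phi|\le U$ on $[t_0-\theta,t_0]$, and $U\theta\ge KL$. Rescale this interval to $[-1,T]$. Then
\[
KLU^{1/3}\le T+1=\theta U^{4/3}\le LU^{4/3},
\]
and the rescaled oscillation is at most $LU^{1/3}\le(T+1)/K$. Since $L\ge c$, Proposition \ref{p:key} applies in case (ii) if $K$ is large. It gives $\|\nabla\phi(t_0)\|_\infty\le B(t_0)/2$, a contradiction. This proves \eqref{e:mainB}.

In general, approximate $\bv$ almost everywhere by smooth fields bounded by $A$. If $\Omega$ is unbounded, also restrict the problem to $\Omega_m$. The bounds just proved and those of Lemma \ref{l:local} are uniform. A subsequence of the solutions therefore converges locally uniformly for $t>0$, with two spatial derivatives, to a weak solution that obeys the same bounds. By uniqueness for the linear problem, the limit satisfies \eqref{e:mild}.
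\end{proof}

\section{Estimates for the rescaled equation}\label{s:scaled}

In this section, $\phi$ satisfies the hypotheses of Proposition \ref{p:key} with $\delta$ small, and $\Omega$ denotes the dilated domain. Constants do not depend on $\delta$, $\ep$, or $T$. By Lemma \ref{l:local}, on $[0,T]$,
\begin{equation}\label{e:reg}
\begin{gathered}
|D^2\phi|+|D^3\phi|\le C,\qquad|f|\le C\ep^2,\\
|\phi(t)-\phi(t')|\le C\big(|t-t'|^{1/4}+|t-t'|\big).
\end{gathered}
\end{equation}
The curvature $\kappa$ of $\pa\Omega$ satisfies $|\kappa|\le C\ep$. For every Neumann function $g$,
\begin{equation}\label{e:curv}
\pa_n|\nabla g|^2=-2\kappa|\nabla g|^2\qquad\text{on }\pa\Omega .
\end{equation}
By truncating the distance to the boundary, we fix a function $\zeta_0$ with $\pa_n\zeta_0=1$ and $\|\zeta_0\|_{C^2}\le C$.

\subsection{A one-sided bound on the Laplacian}

For $t\in[0,T]$, define
\[
\Lambda(t)=\inf_W\,\max_{\overline\Omega}\big(\Delta\phi(t)-4\Delta W+2W^2\big),
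\]
where $W$ ranges over smooth Neumann functions. Integrating over $\Omega$ shows that $\Lambda\ge0$, and the choice $W=0$ shows that $\Lambda\le C$. Also $|\Lambda(t)-\Lambda(t')|\le\|\Delta\phi(t)-\Delta\phi(t')\|_\infty$, so $\Lambda$ is continuous.

\begin{lemma}\label{l:fold}
For each $t\in[0,T]$ there are smooth Neumann functions $V$ and $\rho>0$ such that
\begin{equation}\label{e:fold}
\Delta(\phi-4V)+2V^2=\Lambda,\qquad\Delta\rho=V\rho,\qquad\int_\Omega\rho=1 .
\end{equation}
Moreover, $|V|+|\nabla V|+|\Delta V|\le C$ and $\int_{\pa\Omega}\rho\le C$.
\end{lemma}

\begin{proof}
Let $\Lambda<\lambda\le\Lambda+1$. The Neumann problem $-4\Delta V=\lambda-\Delta\phi-2V^2$ has a subsolution by the definition of $\Lambda$, and large constants are supersolutions. Hence it has a solution. Let $\zeta$ be a Neumann cutoff function at unit scale around any point. Testing with $\zeta^4$ gives
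\[
2\int\zeta^4V^2=\int\zeta^4(\lambda-\Delta\phi)+4\int V\Delta\zeta^4\le C+C\int\zeta^2|V| .
\]
So $V^2$ and $\Delta V$ are uniformly bounded in $L^1$ on unit balls. In dimension two, local elliptic estimates then bound $V$ in $L^q$ on unit balls for every $q<\infty$, then in $W^{2,q}$, and then in $C^{2,1/2}$. Letting $\lambda\downarrow\Lambda$, we obtain $V$ with the stated bounds.

Let $\rho>0$ be the normalized first Neumann eigenfunction of $-\Delta+V$, with eigenvalue $\lambda_1$. For $W=V+\sigma\rho$,
\[
\Delta\phi-4\Delta W+2W^2=\Lambda+4\sigma\lambda_1\rho+2\sigma^2\rho^2 .
\]
If $\lambda_1\ne0$, a small $\sigma$ of the right sign makes this less than $\Lambda$ on $\overline\Omega$, which is impossible. Hence $\Delta\rho=V\rho$. Finally, $\int_{\pa\Omega}\rho=\int_\Omega\rho(\Delta-V)\zeta_0\le C$.
\end{proof}

\begin{lemma}\label{l:oleinik}
For $0<t\le T$, $\Lambda(t)\le C(t^{-2/5}+\ep^{2/7})$.
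\end{lemma}

\begin{proof}
Fix $t$, take $V$ and $\rho$ from Lemma \ref{l:fold}, and set $\chi=\phi-4V$, so that $\Delta\chi=\Lambda-2V^2$. Let $D^-\Lambda$ denote the upper left derivative of $\Lambda$ at $t$.

\emph{Claim 1.} $D^-\Lambda\le-\int\rho|D^2\chi|^2+C\ep$.

For every Neumann function $W$,
\[
\int\rho(-4\Delta W+2W^2)=\int\rho(-4VW+2W^2)\ge-2\int\rho V^2,
\]
with equality for $W=V$. Hence $\Lambda(t')\ge\int\rho(\Delta\phi(t')-2V^2)$ for all $t'$, with equality at $t'=t$. Since $\int\rho\Delta\phi(t')=\int\rho V\phi(t')$, it follows that
\begin{equation}\label{e:dini}
D^-\Lambda\le\int\rho V\pa_t\phi\le-\int\rho V\Big(\Delta^2\phi+\frac12|\nabla\phi|^2\Big)+C\ep^2 .
\end{equation}
Set
\[
q=2|D^2V|^2-(\Delta V)^2,\qquad\Sigma=4\big(V\Delta V-|\nabla V|^2\big)-\frac12|\nabla\chi|^2 .
\]
In dimension two, $q\ge0$. Direct computation gives
\begin{align*}
\Delta\big(V\Delta V-|\nabla V|^2\big)&=V\Delta^2V-q,\\
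\tfrac12\Delta|\nabla\chi|^2&=|D^2\chi|^2-4V\nabla V\cdot\nabla\chi,\\
\Delta^2\phi+\tfrac12|\nabla\phi|^2&=4\Delta^2V+4\nabla V\cdot\nabla\chi-\Sigma .
\end{align*}
The first line is Miranda's identity. The other two use $\Delta\chi=\Lambda-2V^2$. Together they give
\begin{equation}\label{e:identity}
V\Big(\Delta^2\phi+\frac12|\nabla\phi|^2\Big)=|D^2\chi|^2+4q+(\Delta-V)\Sigma .
\end{equation}
By \eqref{e:bc} and \eqref{e:fold}, the functions $V$, $\Delta V$, and $\chi$ are Neumann. Hence, by \eqref{e:curv},
\[
\int_\Omega\rho(\Delta-V)\Sigma=\int_{\pa\Omega}\rho\,\pa_n\Sigma=\int_{\pa\Omega}\kappa\rho\big(8|\nabla V|^2+|\nabla\chi|^2\big)\ge-C\ep .
\]
Claim 1 now follows from \eqref{e:dini} and \eqref{e:identity}.

\emph{Claim 2.} $\int\rho|D^2\chi|^2\ge c\Lambda^{7/2}$.

We may assume that $\Lambda>0$. Let $m$ be the integral of $\rho$ over the set $\{V^2\le\Lambda/4\}$. On this set $|D^2\chi|^2\ge\frac12(\Delta\chi)^2\ge\Lambda^2/8$. Let $\beta$ be a smooth nondecreasing odd function with $\beta(z)=1$ for $z\ge1/2$. Since $\nabla V$, $\Delta V$, and $\Lambda$ are bounded,
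\[
\frac{\sqrt\Lambda}2(1-m)\le\int\rho V\beta(V/\sqrt\Lambda)=\int\rho\,\Delta\big[\beta(V/\sqrt\Lambda)\big]\le\frac{Cm}\Lambda .
\]
Thus $m\ge c\Lambda^{3/2}$, which proves Claim 2.

We have shown that $D^-\Lambda\le-c\Lambda^{7/2}+C\ep$. For $K$ large, this is impossible at a first time when $\Lambda$ reaches $K(t^{-2/5}+\ep^{2/7})$.
\end{proof}

\subsection{Comparison with subsolutions}

For $s\ge1$, let $\cR_s=(1-s\Delta)^{-1}$, with the Neumann condition. This operator preserves positivity and constants, so $(\cR_sg)^2\le\cR_s(g^2)$. If $g$ is Neumann, then
\begin{equation}\label{e:res}
\cR_s\Delta g=\Delta\cR_sg=\frac{\cR_sg-g}s .
\end{equation}
Throughout this subsection we fix $\eta$ with $\ep^{2/7}\le\eta\le1$.

\begin{lemma}\label{l:sub}
There is a constant $C_1$ such that $\Phi=\cR_{\eta^{-2}}^2\phi-C_1\eta t$ satisfies, on $[0,T]$,
\begin{gather*}
\pa_t\Phi+\frac12|\nabla\Phi|^2\le0,\qquad|\nabla\Phi(t)|^2\le\|\nabla\phi(t)\|_\infty^2+C\eta,\\
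|\Delta\Phi|\le C\eta,\qquad|\Phi+C_1\eta t-\phi|\le C\eta^{-2}.
\end{gather*}
In particular, $\Phi$ is nonincreasing in time.
\end{lemma}

\begin{proof}
Let $s=\eta^{-2}$ and $\cR=\cR_s$. Note that $\ep s\le\min(\eta,\ep^{3/7})$. For smooth $g$ with $|\nabla g|\le2$, the function $h=\cR g$ satisfies
\[
(1-s\Delta)|\nabla h|^2=2\nabla h\cdot\nabla g-|\nabla h|^2-2s|D^2h|^2\le|\nabla g|^2-2s|D^2h|^2 .
\]
By \eqref{e:curv}, $\pa_n|\nabla h|^2\le b:=C\ep\|\nabla h\|_\infty^2$. The maximum principle, applied to $|\nabla h|^2-b\zeta_0$, gives
\[
|\nabla h|^2+2s\cR|D^2h|^2\le\cR|\nabla g|^2+C\ep s\|\nabla h\|_\infty^2 .
\]
Since $\ep s$ is small, $\|\nabla h\|_\infty\le C$, and the last term is at most $C\ep s$. Applying this with $g=\phi$ and then with $g=\cR\phi$, we obtain
\[
|\nabla\cR^2\phi|^2\le\cR^2|\nabla\phi|^2+C\eta,\qquad(\Delta\cR^2\phi)^2\le2\cR|D^2\cR\phi|^2\le C/s .
\]
By \eqref{e:res} and \eqref{e:reg}, $|\cR\Delta^2\phi|\le C/s$ and $|\cR^2\phi-\phi|\le Cs$. The lemma follows by applying $\cR^2$ to \eqref{e:scaled}.
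\end{proof}

We say that $\psi$ is a \emph{$\gamma$-subsolution} on $[t_1,t_2]$ if it is smooth and Neumann, satisfies the bounds $|\nabla\psi|\le C$ and $|\Delta\psi|\le C\eta$ that Lemma \ref{l:sub} gives for $\Phi$, and
\[
\pa_t\psi+\frac12|\nabla\psi|^2\le\gamma .
\]

\begin{lemma}\label{l:comp}
Let $\eta^{-5/2}\le t_1<t_2\le T$, and let $\psi$ be a $\gamma$-subsolution on $[t_1,t_2]$. Then
\[
\min(\Phi-\psi)(t_2)\ge\min(\Phi-\psi)(t_1)-(\gamma+C\eta^{1/6})(t_2-t_1)-C\eta^{-2}.
\]
\end{lemma}

\begin{proof}
Let $s=\eta^{-2/3}$, $\cR=\cR_s$, and $w=\phi-\psi$. Fix $t\in[t_1,t_2]$. Let $k$ be the minimum of $\cR w(t)$, attained at $x_0\in\overline\Omega$. We claim that
\begin{equation}\label{e:claim}
(\cR|\nabla w|^2)(x_0)\le C\eta^{1/3}.
\end{equation}
By Lemmas \ref{l:fold} and \ref{l:oleinik},
\begin{equation}\label{e:lapw}
\Delta w\le C\eta+4\Delta V-2V^2 .
\end{equation}
The Neumann function $\cR w$ has a minimum at $x_0$, so $\cR\Delta w(x_0)\ge0$. Also $\cR^2w\ge k$, so \eqref{e:res} gives $\cR^2\Delta w(x_0)\ge0$. Since $|\cR\Delta V|\le C/s$ and $\eta\le1/s$, it follows from \eqref{e:lapw} that
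\begin{equation}\label{e:Vsmall}
(\cR V^2)(x_0)+(\cR^2V^2)(x_0)\le C/s .
\end{equation}
Again by \eqref{e:lapw} and \eqref{e:res},
\[
w-4V\ge\cR(w-4V)-C\eta s\ge k-4\cR V-C\eta s .
\]
So the negative part of $z=w-k$ is at most $4|V|+4\cR|V|+C\eta s$. Since $\cR z(x_0)=0$, \eqref{e:Vsmall} gives
\[
(\cR|z|)(x_0)\le C(s^{-1/2}+\eta s)\le C\eta^{1/3}.
\]
Let $\beta(z)=\sqrt{1+z^2}-1$. The quantities $\beta$, $|\beta'|$, and $1-\beta''$ are at most $C|z|$, and $\nabla w$ and $\Delta w$ are bounded. Therefore
\[
|\nabla w|^2=\Delta[\beta(z)]-\beta'(z)\Delta w+(1-\beta''(z))|\nabla w|^2\le\Delta[\beta(z)]+C|z| .
\]
By \eqref{e:res}, $\cR\Delta[\beta(z)]\le\cR\beta(z)/s\le C\cR|z|$. This proves \eqref{e:claim}.

Now $\pa_tw\ge-\Delta^2\phi+f-\gamma-C|\nabla w|$, and $|\cR\Delta^2\phi|\le C/s$. Hence $\pa_t\cR w(x_0)\ge-\gamma-C\eta^{1/6}$. The Lipschitz function $t\mapsto\min\cR w(t)$ therefore has derivative at least $-\gamma-C\eta^{1/6}$ almost everywhere. We conclude by using $|\cR w-w|\le Cs$ and the last bound in Lemma \ref{l:sub}.
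\end{proof}

\subsection{The speed of descent}

For $1\le\tau\le t\le T$, set
\[
D(\tau,t)=\max_{x}\frac{\phi(x,t-\tau)-\phi(x,t)}\tau .
\]
By \eqref{e:reg}, $|D|\le C$. If $\tau\ge\eta^{-3}$, replacing $\phi$ by $\Phi$ changes $D(\tau,t)$ by at most $C\eta$.

\begin{lemma}\label{l:step}
Let $\eta^{-5/2}\le t_1<t_2\le T$ and $\ell=t_2-t_1$. Let $\gamma,b,M\ge0$, and let $\Psi$ be a $\gamma$-subsolution on $[t_1,t_2]$ such that
\[
\frac12|\nabla\Psi|^2\le b,\qquad\Psi(t_1)\le\Phi(t_1)+M,\qquad\Psi(t_2)\ge\Phi(t_2).
\]
If $0<\nu<\mu\le1/2$ and $\tau:=\nu\ell\ge\eta^{-3}$, then
\[
D(\tau,t_2)\le\frac{\mu}{\mu-\nu}\,b+\frac{2\mu}\nu\Big(\frac M\ell+\gamma\Big)+\frac{C\eta^{1/6}}\nu .
\]
\end{lemma}

\begin{proof}
Let $\psi(t)=(1-\mu)\Phi(t-\nu(t-t_1))+\mu\Psi(t)$. By the Cauchy-Schwarz inequality, for all vectors $\xi$ and $\xi'$,
\[
|(1-\mu)\xi+\mu\xi'|^2\le(1-\mu)(1-\nu)|\xi|^2+\Big(\mu+\frac{\mu\nu(1-\mu)}{\mu-\nu}\Big)|\xi'|^2 .
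\]
Hence $\psi$ is a $\gamma'$-subsolution, with $\gamma'=\mu\gamma+\mu\nu(1-\mu)b/(\mu-\nu)$. We have $\Phi-\psi\ge-\mu M$ at time $t_1$, and $\psi(t_2)\ge(1-\mu)\Phi(t_2-\tau)+\mu\Phi(t_2)$. Lemma \ref{l:comp} gives
\[
(1-\mu)\big(\Phi(t_2-\tau)-\Phi(t_2)\big)\le\mu M+(\gamma'+C\eta^{1/6})\ell+C\eta^{-2}.
\]
It remains to divide by $(1-\mu)\tau$.
\end{proof}

\begin{lemma}\label{l:descent}
If $2^{72}\le\tau\le\sqrt T$ and $3T/4\le t\le T$, then
\[
D(\tau,t)\le C(\delta+\tau^{-1/72}).
\]
\end{lemma}

\begin{proof}
Define
\[
\tau_0=\tau,\qquad N_j=\min(\tau_j^{1/72},\ep^{-1/84}),\qquad\tau_{j+1}=N_j\tau_j,\qquad\eta_j=N_j^{-24}.
\]
Then $N_j\ge2$, $\ep^{2/7}\le\eta_j\le1$, and $\tau_j\ge\eta_j^{-3}$. Let $J$ be the least index with $N_J^3\tau_J>T/8$. Since $\tau\le\sqrt T$, we have $J\ge1$. The numbers $N_j^3\tau_j$ at least double at each step, so
\begin{equation}\label{e:windows}
\sum_{j<J}N_j^3\tau_j\le\frac T4,\qquad\tau_J\le\frac T{8N_{J-1}^2},\qquad J\le\log_2T .
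\end{equation}

\emph{Claim 1.} If $j<J$, $t_2\le T$, and $t_1:=t_2-N_j^3\tau_j\ge T/2$, then
\[
D(\tau_j,t_2)\le\sup_{t_1\le t'\le t_2}D(\tau_{j+1},t')+C/N_j .
\]
Write $N=N_j$ and $\theta=\tau_{j+1}$, and take $\Phi$ with $\eta=\eta_j$. Let $b$ be the maximum of $(\Phi(t'-\theta)-\Phi(t'))/\theta$ over $\overline\Omega\times[t_1,t_2]$. Then $0\le b\le C$, and $b$ exceeds the supremum in the claim by at most $C\eta$. By convexity,
\[
\Psi(t')=\frac1\theta\int_{t'-\theta}^{t'}\Phi(\sigma)\,d\sigma
\]
is a $0$-subsolution, and so $\frac12|\nabla\Psi|^2\le-\pa_t\Psi\le b$. Since $\Phi$ is nonincreasing, $\Phi\le\Psi\le\Phi+b\theta$. We apply Lemma \ref{l:step} with $\mu=N^{-2}$, $\nu=N^{-3}$, and $M=b\theta$. As $\eta^{1/6}=N^{-4}$, we obtain
\[
D(\tau_j,t_2)\le\frac{N}{N-1}\,b+\frac{2b}N+\frac CN\le b+\frac CN ,
\]
which proves Claim 1.

\emph{Claim 2.} If $T/2\le t_2\le T$, then $D(\tau_J,t_2)\le C(\delta+1/N_{J-1})$.

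Take $\Phi$ with $\eta=\eta_J$, and let $t_1=\tau_J$, so that $\ell\ge T/4$. Let $\Psi$ be independent of time, equal to $\Phi(0)$ in case (i) of Proposition \ref{p:key} and to the constant $\max\Phi(0)$ in case (ii). In both cases $\Psi\ge\Phi(0)\ge\Phi(t_2)$. By Lemma \ref{l:sub} and \eqref{e:reg}, the hypotheses of Lemma \ref{l:step} hold with
\[
\gamma=b=\delta+C\eta,\qquad M=\delta T+C\tau_J .
\]
We take $\nu=\tau_J/\ell$ and $\mu=2\nu$. Then $\mu\le1/2$ by \eqref{e:windows}, and $\nu\ge N_J^{-3}/8$ by the definition of $J$. Hence $D(\tau_J,t_2)\le C(\delta+\tau_J/T+1/N_J)$, and Claim 2 follows from \eqref{e:windows}.

Starting from $t\ge3T/4$, we apply Claim 1 for $j=0,\dots,J-1$ and then Claim 2. By \eqref{e:windows}, all times $t_1$, $t_2$ in Claim 1 are at least $T/2$. Since $\tau_j\ge2^j\tau$, we obtain
\[
D(\tau,t)\le C\delta+C\sum_{j<J}\frac1{N_j}\le C\big(\delta+\tau^{-1/72}+\ep^{1/84}\log T\big).
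\]
The last term is at most $\delta$ by hypothesis.
\end{proof}

\section{Ancient solutions}\label{s:ancient}

Let $\cA$ be the set of smooth functions $\phi$ on $\RR^2\times(-\infty,0]$ that solve
\begin{equation}\label{e:pure}
\pa_t\phi+\Delta^2\phi+\frac12|\nabla\phi|^2=0
\end{equation}
and such that, for each $t$, there is a smooth function $V$ on $\RR^2$ with
\begin{equation}\label{e:zero}
\Delta(\phi-4V)+2V^2=0 .
\end{equation}
The set $\cA$ is invariant under translations in space, backward translations in time, addition of constants, and the maps
\begin{equation}\label{e:sym}
\phi\mapsto r^2\phi(rx,r^4t),\qquad\phi\mapsto\phi(x+\xi t,t)-\xi\cdot x-\frac12|\xi|^2t .
\end{equation}
The goal of this section is the following Liouville theorem.

\begin{theorem}\label{t:liouville}
Let $\phi\in\cA$ satisfy $|\nabla\phi|\le1$. Suppose that there are $0<a<1/2$ and $C_0$ such that
\begin{equation}\label{e:slow}
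\phi(x,t-\tau)-\phi(x,t)\le C_0\tau^{1-a}\qquad\text{for all }x\in\RR^2,\ t\le0,\ \tau\ge1 .
\end{equation}
Then $\nabla\phi\equiv0$.
\end{theorem}

\subsection{Estimates on local averages}

In this subsection, constants are absolute. Let $\omega$ be the multiple of $(1-|x|^2)_+^8$ with integral one, and let $\omega_r=r^{-2}\omega(\cdot/r)$. The functions $(\Delta\omega)^2/\omega$ and $|\nabla\Delta\omega|^2/\omega$ are bounded on $B_1$.

\begin{lemma}\label{l:avg}
Let $\phi\in\cA$ and $u=\omega_r*\phi$. Then, for all $x,y\in\RR^2$, $t\le0$, and $\tau>0$,
\begin{gather}
\Delta u+\omega_r*V^2\le Cr^{-4},\label{e:semi}\\
u(x,t)\le u(y,t-\tau)+\frac{|x-y|^2}{2\tau}+Cr^{-6}\tau .\label{e:upper}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{e:zero}, $\Delta u=4(\Delta\omega_r)*V-2\omega_r*V^2$, and \eqref{e:semi} follows from Young's inequality. Next, fix a point and let $\xi$ be the value of $\nabla u$ there. At this point,
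\[
\pa_tu+\frac12|\nabla u|^2=-\frac12\omega_r*|\nabla\phi-\xi|^2-\sum_{i}(\pa_i\Delta\omega_r)*(\pa_i\phi-\xi_i)\le\frac12\int\frac{|\nabla\Delta\omega_r|^2}{\omega_r}=Cr^{-6}.
\]
Integrating along the segment from $(y,t-\tau)$ to $(x,t)$ gives \eqref{e:upper}.
\end{proof}

The next two lemmas give a matching lower bound.

\begin{lemma}\label{l:growth}
There is $K\ge1$ such that no $\phi\in\cA$ satisfies, with $u=\omega*\phi$,
\[
u(0,0)=0,\qquad u(x,t)\ge-|x|^2+K|t|\quad\text{for }|x|\le8,\ -1\le t\le0 .
\]
\end{lemma}

\begin{proof}
Suppose that $\phi$ satisfies these conditions. Let $t_1\in[-1/K,0)$ be the last time at which $u(0,t_1)=1$. On $[t_1,0]$ we have $u(0,t)\le1$, and $u\ge-64$ in $\overline{B_8}$.

\emph{Claim 1.} $\|\phi(t)\|_{L^2(B_2)}\le C$ for $t_1\le t\le0$.

We multiply \eqref{e:semi} by $\log(8/|x|)$ and integrate over $B_8$. The term with $\Delta u$ equals $2\pi$ times the difference between the mean of $u$ on $\pa B_8$ and $u(0,t)$, so it is bounded below. Hence $\int_{B_6}V^2\le C$. The function $\chi=\phi-4V$ is superharmonic by \eqref{e:zero}, so
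\[
\chi\ge\omega*\chi=u-4\omega*V\ge-C\quad\text{in }B_5,\qquad\inf_{B_1}\chi\le(\omega*\chi)(0)\le C .
\]
A nonnegative superharmonic function in $B_4\subset\RR^2$ has its $L^2(B_2)$ norm bounded by a constant times its infimum over $B_1$. This is the weak Harnack inequality \cite[Theorem 8.18]{GT01}. Applying it to $\chi+C$ proves Claim 1.

Let $\zeta\in C_c^\infty(B_2)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Set $\theta=\zeta^2$ and $g=\theta\phi$. By Claim 1,
\begin{equation}\label{e:cacc}
\int\theta|\nabla\phi|^2=-\int\phi\Delta g+\frac12\int\phi^2\Delta\theta\le C(1+\|\Delta g\|_2).
\end{equation}

\emph{Claim 2.} $\int_{t_1}^0\|\Delta g\|_2^2\,dt\le C$.

Testing \eqref{e:pure} with $\theta^2\phi$ gives
\[
\frac12\frac d{dt}\|g\|_2^2+\int\Delta\phi\,\Delta(\theta^2\phi)=-\frac12\int\theta^2\phi|\nabla\phi|^2 .
\]
Let $h=\Delta g-\theta\Delta\phi=2\nabla\theta\cdot\nabla\phi+\phi\Delta\theta$. Then
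\[
\Delta\phi\,\Delta(\theta^2\phi)=(\Delta g)^2-h^2+8|\nabla\zeta|^2\phi(\Delta g-h),
\]
and $\|h\|_2^2\le C(1+\|\Delta g\|_2)$ by \eqref{e:cacc}. For the cubic term, we use $\theta\nabla\phi=\nabla g-2\zeta\phi\nabla\zeta$, the identity $(\zeta\phi)^4=g^2\phi^2$, and the Gagliardo-Nirenberg inequalities:
\[
\Big|\int\theta^2\phi|\nabla\phi|^2\Big|\le C\|\theta\nabla\phi\|_4^2\le C\big(\|\nabla g\|_4^2+\|g\|_\infty\big)\le C\big(\|\Delta g\|_2^{3/2}+\|\Delta g\|_2^{1/2}\big).
\]
Hence $\frac d{dt}\|g\|_2^2+\|\Delta g\|_2^2\le C$, which proves Claim 2.

By \eqref{e:pure}, \eqref{e:cacc}, and the two claims,
\[
1=u(0,t_1)-u(0,0)=\int_{t_1}^0\!\int\Big(\phi\Delta^2\omega+\frac12\omega|\nabla\phi|^2\Big)\le C\int_{t_1}^0(1+\|\Delta g\|_2)\,dt\le\frac C{\sqrt K}.
\]
This is false for large $K$.
\end{proof}

\begin{lemma}\label{l:hopf}
Let $\phi\in\cA$ have bounded gradient, and let $u=\omega_r*\phi$, $x_0\in\RR^2$, and $\tau_0\ge r^4$. There are $\tau\in[\tau_0,2\tau_0]$ and a minimum point $y$ of
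\[
u(\cdot,-\tau)+\frac{|\cdot-x_0|^2}{2(\tau+r^4)}
\]
such that, for all $x$,
\[
u(x,0)-u(x_0,0)\le\frac{|x-y|^2}{2\tau}-\frac{|x_0-y|^2}{2(\tau+r^4)}+Cr^{-6}\tau .
\]
\end{lemma}

\begin{proof}
By scaling, we may take $r=1$. Set
\[
\psi(x,t)=-\frac{|x-x_0|^2}{2(1-t)},\qquad m(t)=\min_x(u-\psi)(x,t).
\]
The minimum is attained, and $m$ is continuous. With $K$ from Lemma \ref{l:growth}, let $t_0$ minimize $m(t)+Kt$ over $[-\tau_0-1,0]$.

Suppose that $t_0\ge-\tau_0$, and let $m(t_0)$ be attained at $x_1$. Then $u-\psi\ge m(t_0)+K(t_0-t)$ for $t_0-1\le t\le t_0$, with equality at $(x_1,t_0)$. We translate this point to the origin and apply the second map in \eqref{e:sym} with $\xi=\nabla\psi(x_1,t_0)$. These operations commute with convolution by $\omega$. Up to a constant, they turn $\psi$ into $-|x|^2/(2(1-t_0-t))$, which is at least $-|x|^2$. After subtracting a constant, we obtain a solution excluded by Lemma \ref{l:growth}.

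Hence $\tau=-t_0$ lies in $[\tau_0,2\tau_0]$. If $m(-\tau)$ is attained at $y$, then
\[
u(x_0,0)\ge m(0)\ge u(y,-\tau)+\frac{|x_0-y|^2}{2(\tau+1)}-K\tau .
\]
We subtract this from \eqref{e:upper}.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{t:liouville}]
Constants in this proof may depend on $\phi$ and on the exponents. We call $\alpha\in(0,1)$ a \emph{growth exponent} if
\[
|\phi(x,t)-\phi(y,t)|\le C(1+|x-y|^\alpha)\qquad\text{for all }x,y,t .
\]
Let $R=|x-y|\ge1$. By \eqref{e:upper}, \eqref{e:slow}, and the bound $|\omega_r*\phi-\phi|\le r$,
\[
\phi(x,t)-\phi(y,t)\le C\big(\tau^{1-a}+R^2/\tau+r^{-6}\tau+r\big),\qquad\tau\ge1 .
\]
The choice $\tau=R^{2/(2-a)}$, $r=\tau^{a/6}$ shows that $(2-2a)/(2-a)$ is a growth exponent.

Now let $\alpha$ be any growth exponent. For $\ell\ge1$, set
\[
\tau_0=\ell^{2-\alpha},\qquad r=\ell^{(4-3\alpha)/10},\qquad R=\ell^{(3-\alpha)/5},\qquad E=\ell^{(4\alpha-2)/5}.
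\]
Then $r^4\le\tau_0$, $1\le r\le R\le\ell$, and
\begin{equation}\label{e:balance}
\frac{R\ell}{\tau_0}=\frac{\ell^2r^4}{\tau_0^2}=\frac{\tau_0}{r^6}=\frac{R^2}{r^4}=E .
\end{equation}
We apply Lemma \ref{l:hopf} to $u=\omega_r*\phi$. Since $y$ is a minimum point,
\[
\frac{|y-x_0|^2}{6\tau_0}\le u(x_0,-\tau)-u(y,-\tau)\le C(1+|y-x_0|^\alpha),
\]
so $|y-x_0|\le C\ell$. For $|x-x_0|\le R$, the bound in Lemma \ref{l:hopf} is therefore at most a constant times the sum of the first three quantities in \eqref{e:balance}. As $x_0$ is arbitrary and we may translate in time,
\begin{equation}\label{e:osc}
|u(x,t)-u(x_0,t)|\le CE\qquad\text{if }|x-x_0|\le R,\ t\le0 .
\end{equation}
Since $|u-\phi|\le Cr^\alpha$, it follows that
\[
\alpha'=\max\Big(\frac{4\alpha-2}{3-\alpha},\ \frac{\alpha(4-3\alpha)}{6-2\alpha}\Big)
\]
is also a growth exponent. The map $\alpha\mapsto\alpha'$ is continuous, and $0<\alpha'<\alpha$ on $(0,1)$. Its iterates therefore tend to zero, so there is a growth exponent $\alpha<1/2$.

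Fix such an $\alpha$ and a time $t$. Let $\zeta\in C_c^\infty(B_R)$ be nonnegative and equal to $1$ on $B_{R/2}$, with $\zeta+R^2|\Delta\zeta|\le C$. By \eqref{e:semi}, \eqref{e:balance}, and \eqref{e:osc},
\[
\int\zeta\,(\omega_r*V^2)\le CR^2r^{-4}+\int|\Delta\zeta|\,|u-u(0,t)|\le CE .
\]
As $\ell\to\infty$, we have $E\to0$, $R\to\infty$, and $r/R\to0$. Hence $V=0$. By \eqref{e:zero}, $\phi(t)$ is harmonic. It grows sublinearly, so it is constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
Suppose that the proposition fails for a sequence $\delta_m\to0$. We obtain $\ep_m\to0$, $T_m\to\infty$, solutions $\phi_m$, and points $x_m$ with $|\nabla\phi_m(x_m,T_m)|>1/4$. Translate $(x_m,T_m)$ to the origin, and subtract a constant so that $\phi_m(0,0)=0$. Solutions on a torus are lifted to the plane.

Along a subsequence, the dilated domains converge smoothly on compact sets to the plane or to a half-plane. By \eqref{e:reg}, the $\phi_m$ converge locally uniformly for $t\le0$, with two spatial derivatives, to a function $\phi$. Their third derivatives converge weakly-$*$. The limit is Neumann, satisfies $|\nabla\phi|\le1$ and $|\nabla\phi(0,0)|\ge1/4$, and
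\[
\iint\Big(\phi\,\pa_t\zeta+\nabla\Delta\phi\cdot\nabla\zeta-\frac12|\nabla\phi|^2\zeta\Big)=0
\]
for all test functions $\zeta$ supported in $t<0$, which need not vanish on the boundary.

Fix $t\le0$. By Lemma \ref{l:oleinik}, the numbers $\Lambda$ associated with $\phi_m(t)$ tend to zero. By Lemma \ref{l:fold}, a subsequence of the corresponding functions $V$ converges locally in $C^1$ to a Neumann weak solution of \eqref{e:zero}. By Lemma \ref{l:descent} and \eqref{e:reg}, $\phi$ satisfies \eqref{e:slow} with $a=1/72$.

In the case of a half-plane, we extend $\phi$ and $V$ by even reflection. In both cases we obtain weak solutions of \eqref{e:pure} and \eqref{e:zero} on $\RR^2$, which are smooth by interior regularity. Thus $\phi\in\cA$, and Theorem \ref{t:liouville} gives $\nabla\phi\equiv0$. This contradicts $|\nabla\phi(0,0)|\ge1/4$.
\end{proof}

\end{document}
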